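\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dd}{\mathrm d}
\newcommand{\g}{\mathsf g}
\newcommand{\F}{\mathsf F}
\newcommand{\Cov}{\mathsf C}
\newcommand{\DD}{\mathsf D}
\newcommand{\UU}{\mathsf U}
\newcommand{\LL}{\mathsf L}
\newcommand{\ZN}{\mathsf Z_{N,\beta}^{\lambda}}
\newcommand{\PN}{\mathbb P_{N,\beta}^{\lambda}}
\newcommand{\Zb}{\mathcal Z_\beta}
\newcommand{\Fluct}{\mathrm{Fluct}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Sharp free energy of the 2CP]{Sharp Free Energy Asymptotics and Multipole Thresholds in the Two-component Plasma}
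\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the canonical two-dimensional two-component plasma with charges smeared at scale $\lambda$. We prove that its free energy has a thermodynamic limit, and we expand this limit as $\lambda\to0$ for every inverse temperature $2\le\beta<4$. At $\beta=2$ we obtain a closed formula with error $O(\lambda^{1/7})$, where the known error was $O(|\log\lambda|^{-1/5})$. For $2<\beta<4$ we identify the contribution of large dipoles, which was the error term in the expansion of Boursier and Serfaty. At each threshold $\beta_p=4-2/p$ with $p\ge2$, it is an explicit positive multiple of $\lambda^{2p-2}|\log\lambda|$, so that all the predicted multipole transitions occur. Between thresholds it is a power of $\lambda$, whose coefficient changes sign in each interval. We also show that Lipschitz linear statistics have fluctuations of order one.

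The proof compares two cutoffs in the sine-Gordon representation, uniformly in the volume. The threshold coefficients come from the exact evaluation of a regularized integral of a power of the Cauchy determinant.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
The two-component plasma is a neutral gas of charges $\pm1$ in the plane with logarithmic interaction. Kosterlitz and Thouless \cite{KT} used it to describe the binding of vortices, with a transition expected at $\beta=4$ in the dilute limit. Pairs begin to form well before this value. For $\beta<2$, point charges have a finite partition function and a thermodynamic limit \cite{Fr,GP,LSZ}. For $\beta\ge2$, the charges must be given a size $\lambda>0$, and the free energy diverges as $\lambda\to0$. More generally, a cluster of $p$ dipoles whose distances are all of order $r$ has the formal weight $r^{p(\beta_p-\beta)}\dd r/r$, where
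\[
\beta_p:=4-\frac2p,\qquad p\ge1 .
\]
This led to the prediction of a multipole transition at every $\beta_p$ \cite{BGN,GN}.

Boursier and Serfaty \cite{BS1} proved that for $\beta\ge2$ most charges belong to small dipoles, and that the free energy per particle is that of independent dipoles up to an error $o_\lambda(1)$. Their error is $|\log\lambda|^{-1/5}$ at $\beta=2$ and a small power of $\lambda$ for $\beta>2$, and they ask for the sharp rate. In \cite{BS2} they went much further for $\beta>2$ by a cluster expansion. For $\beta_p<\beta\le\beta_{p+1}$ they obtain the Mayer terms involving at most $p$ dipoles, with an error per particle of order
\[
R_{\beta,\lambda}^{-2},\qquad R_{\beta,\lambda}:=\lambda^{-\frac{\beta-2}{4-\beta}},
\]
up to logarithms at the thresholds. This error comes from the dipoles of length $R_{\beta,\lambda}$, which are not dilute. Its sharpness, and the occurrence of the transitions at $\beta_p$, are stated there as expectations. For $\beta\ge4$ they obtain an expansion to every order. To our knowledge these are the best available results.

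Here we determine the next term in the whole range $2\le\beta<4$. Our formulas agree with predictions of the physics literature. These rest on a free fermion description at $\beta=2$ \cite{Ga,CJ}, and otherwise on the Bethe ansatz for the sine-Gordon model \cite{Za,ST,KS}.

\subsection{Model}
Let $\chi$ be a bounded radial probability density supported in the unit disc of $\R^2=\CC$. This is the class of \cite{BS2}, and \cite{BS1} treats the uniform density. Set $\chi_\lambda=\lambda^{-2}\chi(\cdot/\lambda)$ and
\[
\g(x)=-\log|x|,\qquad \g_\lambda=\g*\chi_\lambda*\chi_\lambda=\g(\lambda)+\g_1(\cdot/\lambda).
\]
We have $\g_\lambda\le\g$, with equality for $|x|\ge2\lambda$. Charges $d_i=\pm1$ at points $z_i$ have the energy
\[
\F_\lambda=\sum_{i<j}d_id_j\,\g_\lambda(z_i-z_j).
\]
We take $N$ charges of each sign in $\Lambda_N=[0,\sqrt N]^2$, and define
\[
\ZN=\int_{\Lambda_N^{2N}}e^{-\beta\F_\lambda}\dd Z,\qquad \dd\PN=\frac1{\ZN}e^{-\beta\F_\lambda}\dd Z .
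\]
The profile $\chi$ enters the leading terms through the constants
\[
\Zb:=\int_{\R^2}e^{\beta\g_1}\quad(\beta>2),\qquad \kappa_\chi:=\int_0^2e^{2\g_1(r)}r\,\dd r-\log2 .
\]

\subsection{Main results}
We write $\gamma(x)=\Gamma(x)/\Gamma(1-x)$, we let $\gamma_E$ be Euler's constant, and we set
\begin{equation}\label{defL}
\alpha:=2-\frac\beta2,\qquad \nu:=\frac1\alpha,\qquad
\LL_p:=\frac2\pi\left(4^{1-p}\binom{2p-2}{p-1}\right)^2\left(\pi\gamma\Big(\frac1{2p}\Big)\right)^{2p}.
\end{equation}
Thus $\beta=\beta_p$ means $\nu=p$, and $\lambda^{2\nu-2}=R_{\beta,\lambda}^{-2}$.

\begin{theo}\label{th1}
For all $\beta,\lambda>0$, the limit
\[
f(\beta,\lambda):=\lim_{N\to\infty}\frac1N\big(\log\ZN-2N\log N\big)
\]
exists, and $\log\ZN\le2N\log N+Nf(\beta,\lambda)+\log N+2$ for every $N\ge1$. As $\lambda\to0$, the following hold.
\begin{enumerate}
\item Let $\beta=2$, and let $t_\lambda>1$ solve $t_\lambda-\frac12\log t_\lambda=|\log\lambda|+\kappa_\chi-\gamma_E+\frac12\log\frac2\pi$. Then
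\begin{equation}\label{main1}
f(2,\lambda)=\log(2\pi t_\lambda)-1+\frac1{2t_\lambda}+O(\lambda^{1/7}).
\end{equation}
\item Let $\beta_p<\beta<\beta_{p+1}$ with $p\ge1$. There are $\delta>0$ and real numbers $m_j=m_j(\beta,\chi)$ and $c(\beta)$ such that
\begin{equation}\label{main2}
f(\beta,\lambda)=(2-\beta)\log\lambda+\log\Zb-1+\sum_{j=1}^{p-1}m_j\lambda^{2j}+\frac{c(\beta)}{\Zb^{\nu}}\lambda^{2\nu-2}+O(\lambda^{2\nu-2+\delta}).
\end{equation}
\item Let $\beta=\beta_p$ with $p\ge2$. There are $\delta>0$ and real numbers $m_j=m_j(\beta,\chi)$ such that
\begin{equation}\label{main3}
f(\beta,\lambda)=(2-\beta)\log\lambda+\log\Zb-1+\sum_{j=1}^{p-1}m_j\lambda^{2j}+\frac{\LL_p}{\Zb^{p}}\lambda^{2p-2}|\log\lambda|+O(\lambda^{2p-2+\delta}).
\end{equation}
\item The function $c$ does not depend on $\chi$. It is continuous on each interval $(\beta_p,\beta_{p+1})$, and for every $p\ge1$,
\begin{equation}\label{main4}
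c(\beta)=\frac{\LL_p}{p^2(\beta_p-\beta)}+O(1)\qquad\text{as }\beta\to\beta_p,\ \beta>2 .
\end{equation}
In particular, $c$ is nonzero near both ends of each interval and vanishes somewhere inside it.
\end{enumerate}
\end{theo}

Formula \eqref{main1} contains the expansion to all orders in $1/|\log\lambda|$. It begins with
\[
f(2,\lambda)=\log(2\pi|\log\lambda|)-1+\frac{\log|\log\lambda|}{2|\log\lambda|}+O\Big(\frac1{|\log\lambda|}\Big),
\]
which gives the sharp rate in the expansion of \cite[Theorem 1]{BS1} at $\beta=2$. Formula \eqref{main3} shows that none of the predicted transitions is removed by a cancellation. These are transitions in the asymptotics as $\lambda\to0$, and we do not claim that $f$ is singular in $\beta$ at fixed $\lambda$. By item (4), the remainder after the even powers of $\lambda$ has exactly the order $R_{\beta,\lambda}^{-2}$ for $\beta$ close to a threshold, as expected in \cite{BS2}. However, it is smaller by a power of $\lambda$ for at least one $\beta$ in each interval.

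Zamolodchikov's formula \cite{Za} for the sine-Gordon free energy predicts that
\begin{equation}\label{zam}
c(\beta)=-\cot(\pi\nu)\,\frac{\Gamma(\nu-\frac12)^2}{\pi\Gamma(\nu)^2}\left(\pi\gamma\Big(\frac1{2\nu}\Big)\right)^{2\nu}.
\end{equation}
We neither use nor prove \eqref{zam}, but \eqref{main4} confirms all of its poles and residues. Theorem \ref{th1} has two other limitations. Our lower bound on $\log\ZN$ holds in the limit $N\to\infty$, whereas the coarser expansion of \cite{BS1} is uniform in $N$. For $\beta\ge4$, we add nothing to the expansion of \cite{BS2}.

Our second result concerns the linear statistics $\Fluct_N(\xi):=\sum_{i=1}^{2N}d_i\xi(z_i)$. In \cite[Theorem 2]{BS1} they are bounded at the scale $o_\lambda(1)\sqrt N$. They are in fact of order at most one.

\begin{theo}\label{th2}
There is a universal constant $C$ such that, for all $\beta,\lambda>0$, $N\ge1$ and Lipschitz $\xi_0:\R^2\to\R$, the function $\xi=\xi_0(\cdot/\sqrt N)$ satisfies
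\[
\log\E_{\PN}\big[e^{\Fluct_N(\xi)}\big]\le C(\beta^{-1}+\lambda^2)\|\nabla\xi_0\|_{L^\infty}^2 .
\]
\end{theo}

\subsection{Method}
We pass to the grand-canonical ensemble and to its sine-Gordon representation. After rescaling, the term that we seek is the finite part of the infinite-volume pressure as the cutoff is removed. We do not expand it. Instead we show that the renormalized pressure is a Cauchy family in $\lambda$.

In a fixed volume, the ultraviolet problem for all $\beta<4$ has been treated in \cite{NRS,DH,Pe} and recently by Bonnefont, Rajam\"aki and Vargas \cite{BRV}. We need an estimate which is proportional to the volume and has a power rate in $\lambda$. We use the flow equation of Brydges and Kennedy \cite{BK} to a finite order, and the It\^o identity of Lacoin, Rhodes and Vargas \cite{LRV}. Meyer \cite{Me} has proved bounds at each order for all $\beta<4$, in terms of weighted norms of the gradient of the field. We give a short proof of the version that we need, using the charge decomposition and complex translation of \cite{DH}. Large fields are then handled in two ways: by Gaussian domination \cite{FP} in the upper bound, and by a truncated drift in the lower bound, in the spirit of the variational method of \cite{BG}.

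The coefficient of the logarithm at $\beta_p$ is a regularized integral of the $\beta_p$-th power of the modulus of the Cauchy determinant. The integral diverges at each collision of a proper neutral cluster, so even its sign is unclear. We integrate by parts to reduce the squared determinant to a sum over single cycles. Reductions of this type are known for string amplitudes \cite{HTZ}. The resulting integral converges, and its integrand contains the Jacobian of a map whose degree we find by counting real critical points, as in \cite{Va}. At $\beta=2$ we identify the continuum limit in a disc with a Fredholm determinant, which is computed as in \cite{JMP}.

\medskip
\textbf{Plan of the paper:} Section \ref{sec2} contains the thermodynamic limit and the Gaussian representation. Section \ref{sec3} bounds the effective potential order by order, and Section \ref{sec4} deduces the expansion of the pressure. Sections \ref{sec5} and \ref{sec6} compute the coefficients at $\beta_p$ and at $\beta=2$. Theorem \ref{th1} is proved in Section \ref{sec7} and Theorem \ref{th2} in Section \ref{sec8}.

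\subsection{Notation}
\begin{itemize}
\item From Subsection \ref{gauss} on, $\Lambda$ is a square or a disc with $|\Lambda|\ge1$. The set $\Lambda^+$ is its $C$-neighborhood for a large constant $C$, so that $|\Lambda^+|\le C|\Lambda|$.
\item Constants $C$ may depend on the profiles, on the order of the expansion and, locally uniformly, on $\beta$. Unless stated otherwise, they do not depend on $\Lambda$ or on the length scales. The exponent $\delta>0$ depends on $\beta$ and may decrease from line to line.
\item We write $\psi^\lambda=\chi_\lambda*\psi$. A set of charges is neutral if its total charge $q=\sum d_j$ is zero.
\end{itemize}

\section{Thermodynamic limit and Gaussian representation}\label{sec2}

\subsection{Equivalence of ensembles}
With $n$ charges of each sign in a bounded set $\Lambda$, let
\[
Q_n(\Lambda)=\frac1{(n!)^2}\int_{\Lambda^{2n}}e^{-\beta\F_\lambda}\dd Z,\qquad \Xi^\lambda(\Lambda,\zeta)=\sum_{n\ge0}\zeta^{2n}Q_n(\Lambda).
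\]
The next lemma relies on the classical use of charge conjugation, see \cite{Gr,FP}.

\begin{lem}\label{thermo}
Let $\beta,\lambda,\zeta>0$. The limit $P(\lambda,\zeta)=\lim|\Lambda|^{-1}\log\Xi^\lambda(\Lambda,\zeta)$ exists and is the same along squares and along discs. It is convex in $\beta$ and in $\log\zeta$. The first assertion of Theorem \ref{th1} holds, with
\begin{equation}\label{legendre}
f(\beta,\lambda)=\min_{\zeta>0}\big(P(\lambda,\zeta)-2\log\zeta\big)-2 .
\end{equation}
Moreover,
\begin{equation}\label{scaling}
P(\lambda,\zeta)=\lambda^{-2}\Pi(\zeta^2\lambda^{2\alpha}),\qquad\text{where }\Pi(\tau):=P(1,\sqrt\tau).
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: the pressure.} The kernel $\g$ is positive on neutral densities. Hence $\F_\lambda\ge-n\g_\lambda(0)$, and $0\le\log\Xi^\lambda\le2\zeta e^{\beta\g_\lambda(0)/2}|\Lambda|$. Consider two independent neutral systems in disjoint sets $\Lambda_1,\Lambda_2$. Their interaction has mean zero, because it changes sign when the charges of the first system are reversed. By Jensen's inequality,
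\begin{equation}\label{super}
Q_n(\Lambda_1\cup\Lambda_2)\ge\sum_{n_1+n_2=n}Q_{n_1}(\Lambda_1)Q_{n_2}(\Lambda_2).
\end{equation}
So $\log\Xi^\lambda$ is superadditive, and $P_S:=|S|^{-1}\log\Xi^\lambda(S,\cdot)$ converges along squares $S$ to its supremum $P$. A large disc can be filled, up to a vanishing fraction of its area, by translates of a fixed square. The same is true of its complement in the circumscribed square. These two facts give the lower and the upper bound for discs. Convexity follows from H\"older's inequality, and \eqref{scaling} from a dilation.

\smallskip\noindent
\textbf{Step 2: the canonical ensemble.} We have $Q_N(\Lambda_N)\le\zeta^{-2N}e^{NP(\lambda,\zeta)}$ for all $\zeta$. With $N!\le e\sqrt N(N/e)^N$, this gives the upper bound.

Fix a square $S$, and choose $\zeta$ so that the law $\zeta^{2n}Q_n(S)/\Xi^\lambda(S,\zeta)$ on the integers has mean $|S|$. The box $\Lambda_N$ contains $m$ disjoint translates of $S$, with $N-m|S|=O(\sqrt m)$. By \eqref{super} and the local limit theorem,
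\[
Q_N(\Lambda_N)\ge c\,m^{-1/2}\zeta^{-2N}\Xi^\lambda(S,\zeta)^m
\]
for large $N$, with $c>0$ independent of $N$. Hence $\liminf N^{-1}\log Q_N(\Lambda_N)\ge\min_\zeta(P_S-2\log\zeta)$. Along squares of side $2^j$, the functions $P_S-2\log\zeta$ increase to $P-2\log\zeta$. They are continuous and tend to $+\infty$ at $0$ and at $\infty$, so their minima converge. This proves \eqref{legendre}.
\end{proof}

\subsection{The sine-Gordon representation}\label{gauss}
Fix a radial function $w\in C_c^\infty(B(0,\frac12))$ with $w\ge0$ and $\int w^2=1$, and let $u=w*w$. Let $\mathcal W$ be a white noise on $(0,\infty)\times\R^2$ with intensity $\dd t\,\dd y/t$. We set
\[
w_{t,y}=\frac{\sqrt\beta}{t}\,w\Big(\frac{\cdot-y}t\Big),\qquad \varphi_{s,r}=\int_s^r\!\!\int w_{t,y}\,\mathcal W(\dd t,\dd y),\qquad \Cov_{s,r}(x)=\int_s^ru\Big(\frac xt\Big)\frac{\dd t}t .
\]
The field $\varphi_{s,r}$ has covariance $\beta\Cov_{s,r}$ and is smooth if $s>0$. Since $u(0)=1$, we have $\Cov_{0,r}=\g+\log r+\vartheta(\cdot/r)$, where $\vartheta(x)=\vartheta(0)+\int_0^1(1-u(tx))\frac{\dd t}t$ is smooth. Write $\Cov_r^\lambda=\Cov_{0,r}*\chi_\lambda*\chi_\lambda$ and $\vartheta_\varepsilon=\vartheta*\chi_\varepsilon*\chi_\varepsilon$. The kernel $\Cov_r^\lambda$ is nonnegative and vanishes for $|x|\ge r+2\lambda$.

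The effective potential at scale $r$ is
\[
V_r(\psi)=\log\E\,e^{\zeta\mathcal V(\psi+\varphi_{0,r})},\qquad\text{where }\mathcal V(\psi)=2e^{\beta\g_\lambda(0)/2}\int_\Lambda\cos\psi^\lambda .
\]
Expanding the exponential gives
\begin{equation}\label{series}
e^{V_r(\psi)}=\sum_{k\ge0}\frac{\zeta^k}{k!}\sum_{d\in\{\pm1\}^k}\int_{\Lambda^k}M_r\,e^{i\sum_jd_j\psi^\lambda(z_j)}\dd Z,
\end{equation}
where the weight of $k$ charges with total charge $q$ is
\begin{equation}\label{defM}
\begin{aligned}
M_r&=\exp\Big(\frac{k\beta}2\g_\lambda(0)-\frac\beta2\sum_{i,j}d_id_j\Cov^\lambda_r(z_i-z_j)\Big)\\
&=r^{-\beta q^2/2}\exp\Big(-\beta\F_\lambda-\frac\beta2\sum_{i,j}d_id_j\vartheta_{\lambda/r}\Big(\frac{z_i-z_j}r\Big)\Big).
\end{aligned}
\end{equation}
The first line shows that $0\le M_r\le e^{k\beta\g_\lambda(0)/2}$. The second shows that $M_r\to M_\infty:=\mathbf 1_{q=0}e^{-\beta\F_\lambda}$ as $r\to\infty$. Therefore
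\begin{equation}\label{IR}
\lim_{R\to\infty}V_R(0)=\log\Xi^\lambda(\Lambda,\zeta).
\end{equation}

For a smooth complex function $\psi$, we define
\[
[\psi]_{y,r}=\sup_x\frac{r|\nabla\psi(x)|}{(1+|x-y|/r)^3},\qquad \|\psi\|_{y,r}=|\Im\psi(y)|+[\psi]_{y,r}.
\]
Note that $[\psi]_{y,s}\le\frac sr[\psi]_{y,r}$ for $s\le r$, and that $\|\psi\|_{y',r}\le C\|\psi\|_{y,r}$ for $|y-y'|\le Cr$.

\begin{lem}[Gaussian domination]\label{domination}
Let $\zeta\ge0$ and $R>0$. Let $\Q$ be the measure with density $e^{\zeta\mathcal V(\varphi_{0,R})-V_R(0)}$ with respect to the law of $\mathcal W$. For all $A>0$, $0<s\le r$ and $y\in\R^2$,
\[
\E_\Q\,e^{A[\varphi_{s,r}]_{y,s}}\le C_A,
\]
where $C_A$ depends only on $A$, $\beta$ and $w$. In particular this holds for the Gaussian law, for which $\zeta=0$.
\end{lem}

\begin{proof}
Let $X$ be a real linear functional of $\mathcal W$, and let $\psi=\E[X\varphi_{0,R}]$. Since $M_R\ge0$, formula \eqref{series} gives $V_R(\psi)\le V_R(0)$. By the Cameron--Martin formula,
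\[
\E_\Q e^X=e^{\frac12\E X^2+V_R(\psi)-V_R(0)}\le e^{\frac12\E X^2}.
\]
The variables $s^{|m|}\partial^m\varphi_{s,r}(x)$ with $1\le|m|\le3$ have bounded Gaussian variances. By the embedding $W^{2,1}\subset L^\infty$ on discs, $[\varphi_{s,r}]_{y,s}$ is at most a constant times the average of their absolute values against the probability measure proportional to $(1+|x-y|/s)^{-3}\dd x$. Jensen's inequality concludes the proof.
\end{proof}

\section{Estimates on the effective potential}\label{sec3}
In this section $\beta$ is complex, with $0<\Re\beta<4$. The field $\varphi_{s,r}$ is then $\sqrt\beta$ times a real field, so Lemma \ref{domination} still applies to it under the Gaussian law. We write $\bar\alpha=\Re\alpha$ and $\delta_0=\bar\alpha/2\in(0,1)$.

\subsection{Definitions}
\subsubsection*{The flow equation}
The Ursell functions $M_r^T$ are defined by $M_r(I)=\sum_\pi\prod_{J\in\pi}M_r^T(J)$, where $\pi$ runs over the partitions of the set of charges $I$. The coefficient of $\zeta^k$ in $V_r$ is
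\begin{equation}\label{defVk}
V_r^k(\psi)=\frac1{k!}\sum_{d\in\{\pm1\}^k}\int_{\Lambda^k}M_r^T\,e^{i\sum_jd_j\psi^\lambda(z_j)}\dd Z .
\end{equation}
This makes sense for complex $\beta$ and $\psi$, and it is even in $\psi$. The weight $M_r$ factorizes over groups at distance at least $r+2\lambda$. Together with \eqref{defM}, this gives
\begin{equation}\label{ursell}
M_r^T=0\quad\text{if }\operatorname{diam}Z>k(r+2\lambda),\qquad |M_r^T|\le C\lambda^{k(\bar\alpha-2)}.
\end{equation}
Let $\partial_{r,y}$ denote the derivative with respect to $\psi$ in the direction $w_{r,y}$, and set
\[
a_r^k(y,\cdot)=\partial_{r,y}V_r^k,\qquad h_r^k=\frac12\sum_{j=1}^{k-1}a_r^ja_r^{k-j}.
\]
Each term of \eqref{series} solves the heat equation $r\partial_r=\frac12\int\partial_{r,y}^2\,\dd y$. Taking the formal logarithm, we obtain
\begin{equation}\label{flow}
r\partial_rV_r^k=\int\Big(\frac12\partial_{r,y}^2V_r^k+h_r^k(y,\cdot)\Big)\dd y .
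\end{equation}
For $r\ge\lambda$, Duhamel's formula reads
\begin{equation}\label{duhamel}
V_r^k(\psi)=\E V_\lambda^k(\psi+\varphi_{\lambda,r})+\int_\lambda^r\frac{\dd s}s\int\E h_s^k(y,\psi+\varphi_{s,r})\,\dd y .
\end{equation}

\subsubsection*{Local functionals}
A functional $F$ is \emph{local of order $k$ at $(y,s)$} if it is even and is a superposition, by a finite complex measure, of exponentials $e^{i\int\rho\psi}$, where $\rho$ is a sum of $k$ smeared charges $\pm1$ supported in $B(y,Cs)$. An example is $h_s^k(y,\cdot)$ for $s\ge\lambda$. For a functional of order $k$, we put
\[
\widehat F=F-F(0)\ \text{ if $k$ is even},\qquad \widehat F=F\ \text{ if $k$ is odd}.
\]
We write $F\prec_{y,s}m$ if $|F(\psi)|\le Cm\,e^{C\|\psi\|_{y,s}}$ for all smooth complex $\psi$.

\subsection{Bounds at each order}

\begin{lem}\label{contract}
Let $F$ be local of order $k$ at $(y,s)$, with $F\prec_{y,s}1$. For $r\ge s$, the functional $G=\E F(\cdot+\varphi_{s,r})$ satisfies $\widehat G\prec_{y,r}(s/r)^{2-\bar\alpha}$.
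\end{lem}

\begin{proof}
Write $F=\sum_{|q|\le k}F_q$ and $G=\sum G_q$ according to the total charge $q=\int\rho$. Since $F_q(\psi)=\frac1{2\pi}\int_0^{2\pi}e^{-iqt}F(\psi+t)\dd t$, we have $F_q\prec_{y,s}1$. Moreover $F_0$ is even, and it vanishes if $k$ is odd. Let
\[
\tilde\varphi=\varphi_{s,r}-\varphi_{s,r}(y),\qquad \tilde\Cov=\Cov_{s,r}(\cdot-y)-\Cov_{s,r}(0).
\]
Both functions vanish at $y$. We have $[\tilde\Cov]_{y,s}\le C$, and $[\tilde\varphi]_{y,s}$ has bounded exponential moments.

$\bullet$ The case $q\ne0$. We have $\Cov_{s,r}(0)=\log(r/s)$. Writing $\rho=q\delta_y+(\rho-q\delta_y)$ in each exponential and computing the Gaussian expectation, we find
\[
G_q(\psi)=(s/r)^{\beta q^2/2}\,\E F_q\big(\psi+\tilde\varphi+i\beta q\tilde\Cov\big).
\]
Hence $G_q\prec_{y,r}(s/r)^{\Re\beta/2}=(s/r)^{2-\bar\alpha}$.

$\bullet$ The case $q=0$. The function $\tau\mapsto G_0(\tau\psi)=\E F_0\big(\tau(\psi-\psi(y))+\tilde\varphi\big)$ is entire and even. For $|\tau|\le r/s$ it is bounded by $Ce^{C[\psi]_{y,r}}$. The Schwarz lemma gives $G_0-G_0(0)\prec_{y,r}(s/r)^2$.
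\end{proof}

We now consider a second cutoff $\lambda'\le\lambda$, possibly with another profile $\chi'$. The corresponding quantities carry a prime. The fields $\varphi_{s,r}$ are the same for both models.

\begin{prop}\label{pert}
Let $k\ge1$ and $0<\lambda'\le\lambda\le r\le1$. We can write $\widehat V_r^k=\int_{\Lambda^+}v_r^k(y,\cdot)\dd y$, and likewise for the second model, where $v_r^k(y,\psi)$ depends only on $\psi$ in $B(y,Cr)$ and
\begin{align}
v_r^k(y,\cdot)&\prec_{y,r}r^{k\bar\alpha-2},& (v_r^k-v_r'^k)(y,\cdot)&\prec_{y,r}r^{k\bar\alpha-2}(\lambda/r)^{\delta_0},\label{bv}\\
a_r^k(y,\cdot)&\prec_{y,r}r^{k\bar\alpha-1},& (a_r^k-a_r'^k)(y,\cdot)&\prec_{y,r}r^{k\bar\alpha-1}(\lambda/r)^{\delta_0}.\label{ba}
\end{align}
\end{prop}

\begin{proof}
First, \eqref{bv} implies \eqref{ba}. Indeed $a_r^k(y,\cdot)=\int\partial_{r,y}v_r^k(y',\cdot)\dd y'$, and only the points with $|y'-y|\le Cr$ contribute. For these points $\|\tau w_{r,y}\|_{y',r}\le C$ when $|\tau|\le r$, so by Cauchy's estimate the derivative costs a factor $C/r$.

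We prove \eqref{bv} by induction. For $k=1$, we take
\[
v_r^1(y,\psi)=2r^{\alpha-2}e^{-\beta\vartheta_{\lambda/r}(0)/2}\,\mathbf 1_\Lambda(y)\cos\psi^\lambda(y).
\]
The bounds follow from $|\vartheta_{\lambda/r}(0)-\vartheta(0)|\le C\lambda/r$ and $|\psi^\lambda(y)-\psi(y)|\le C(\lambda/r)[\psi]_{y,r}$.

Let $k\ge2$. Fixing $z_1=y$ in \eqref{defVk}, we write $V_\lambda^k=\int_\Lambda F(y,\cdot)\dd y$. By \eqref{ursell}, $F(y,\cdot)$ is local at $(y,\lambda)$ and $F(y,\cdot)\prec_{y,\lambda}\lambda^{k\bar\alpha-2}$. For $\lambda\le s\le r$, the induction hypothesis gives
\[
h_s^k(y,\cdot)\prec_{y,s}s^{k\bar\alpha-2},\qquad (h_s^k-h_s'^k)(y,\cdot)\prec_{y,s}s^{k\bar\alpha-2}(\lambda/s)^{\delta_0}.
\]
In view of \eqref{duhamel}, we define $v_r^k(y,\cdot)=\widehat G$, where
\[
G=\E F(y,\cdot+\varphi_{\lambda,r})+\int_\lambda^r\E h_s^k(y,\cdot+\varphi_{s,r})\frac{\dd s}s .
\]
By Lemma \ref{contract}, the scale $s$ contributes
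\[
s^{k\bar\alpha-2}(s/r)^{2-\bar\alpha}=r^{k\bar\alpha-2}(s/r)^{(k-1)\bar\alpha},
\]
and the initial term contributes the same quantity with $s=\lambda$. Since $k\ge2$, integration against $\dd s/s$ gives the first bound. In the difference, the two initial terms and the scales $\lambda'\le s\le\lambda$ contribute $r^{k\bar\alpha-2}(\lambda/r)^{(k-1)\bar\alpha}$. The scales $s\ge\lambda$ contribute
\[
r^{k\bar\alpha-2}\int_\lambda^r(\lambda/s)^{\delta_0}(s/r)^{(k-1)\bar\alpha}\frac{\dd s}s\le Cr^{k\bar\alpha-2}(\lambda/r)^{\delta_0},
\]
because $\delta_0<\bar\alpha$.
\end{proof}

\subsection{The constant terms}
By \eqref{flow}, we have $r\partial_rV_r^k(0)=\int_{\Lambda^+}e_r^k(y)\dd y$ for $\lambda\le r\le1$, with $e_r^k(y)=\frac12\partial_{r,y}a_r^k(y,0)+h_r^k(y,0)$. The bounds \eqref{ba} and Cauchy's estimate give
\begin{equation}\label{be}
|e_r^k|\le Cr^{k\bar\alpha-2},\qquad |e_r^k-e_r'^k|\le Cr^{k\bar\alpha-2}(\lambda/r)^{\delta_0}.
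\end{equation}
For $p\ge1$, we set
\begin{equation}\label{defB}
\eta_p:=2p\alpha-2=p(\beta_p-\beta),\qquad B_p(\lambda):=\lim_{|\Lambda|\to\infty}\frac{V_1^{2p}(0)}{|\Lambda|}=\frac1{(2p)!}\sum_d\int_{\{z_1=0\}}M_1^T\,\dd Z .
\end{equation}

\begin{coro}\label{vacuum}
There are functions $A_p(\beta)$, holomorphic in $0<\Re\beta<4$ and independent of $\chi$, and numbers $b_p=b_p(\beta,\chi)$, such that for real $\beta\in(0,4)$ and $\lambda\le1$,
\[
B_p(\lambda)=O(\lambda^\delta)+\begin{cases}A_p(\beta)/\eta_p&\text{if }\beta<\beta_p,\\ A_p(\beta)|\log\lambda|+b_p&\text{if }\beta=\beta_p,\\ A_p(\beta)/\eta_p+b_p\lambda^{\eta_p}&\text{if }\beta>\beta_p.\end{cases}
\]
For $\beta>2$, we have $b_1=\Zb$.
\end{coro}

\begin{proof}
If $B(y,Cr)\subset\Lambda$, then $e_r^{2p}(y)$ does not depend on $y$ or on $\Lambda$. By scaling, it equals $r^{\eta_p}\Phi(\lambda/r)$, where $\Phi(\varepsilon)$ is holomorphic in $\beta$. By \eqref{be}, we have $\Phi(\varepsilon)=A_p(\beta)+O(\varepsilon^{\delta_0})$ locally uniformly in $\beta$, with a limit independent of $\chi$. We integrate the flow from $r=\lambda$ to $r=1$ and divide by the volume. This gives
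\[
B_p(\lambda)=A_p(\beta)\int_\lambda^1r^{\eta_p}\frac{\dd r}r+\lambda^{\eta_p}\Big(B_p(1)+\int_\lambda^1\varepsilon^{-\eta_p}\big(\Phi(\varepsilon)-A_p(\beta)\big)\frac{\dd\varepsilon}\varepsilon\Big).
\]
If $\eta_p>0$, the second term is $O(\lambda^\delta)$. If $\eta_p\le0$, extending the last integral to $0$ changes $B_p(\lambda)$ by $O(\lambda^{\delta_0})$. The three cases follow. Finally, by \eqref{defM},
\[
B_1(\lambda)=\int_{|x|\le3}e^{\beta\g_\lambda(x)+\beta(\vartheta_\lambda(x)-\vartheta_\lambda(0))}\dd x+O(1).
\]
For $\beta>2$, dominated convergence gives $\lambda^{\beta-2}B_1(\lambda)\to\Zb$.
\end{proof}

\section{Expansion of the pressure}\label{sec4}
In this section $\beta\in(0,4)$ is real, $0\le\zeta\le2$, and $n$ is an integer with $(n+1)\alpha\ge3$.

\subsection{Comparison with the truncated potential}
Let $U_r=\sum_{k\le n}\zeta^kV_r^k$, and let $\Q$ be the measure of Lemma \ref{domination}.

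\begin{lem}\label{remainder}
Let $\lambda\le r\le1\le R$. For every smooth real $\psi$, we have
\begin{equation}\label{lower}
V_r(\psi)\ge U_r(\psi)-Cr\int_{\Lambda^+}e^{C[\psi]_{y,r}}\dd y .
\end{equation}
Moreover,
\begin{equation}\label{upper}
\E_\Q\big[V_r(\varphi_{r,R})-U_r(\varphi_{r,R})\big]\le Cr|\Lambda| .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: pointwise bounds.} For $0<s\le1$, set
\[
a_s=\sum_{k\le n}\zeta^ka_s^k,\qquad H_s=\frac12\sum_{\substack{j,k\le n\\ j+k>n}}\zeta^{j+k}a_s^ja_s^k .
\]
They vanish for $y\notin\Lambda^+$. For $s\le\lambda$ and real fields, \eqref{ursell} gives
\[
|a_s^k|\le C\lambda^{k\alpha-2}\|w_{s,y}\|_{L^1}\le C\lambda^{k\alpha-2}s .
\]
In this range we thus have $|H_s|\le Cs^2/\lambda\le Cs$, and $s|a_s|\le K$ for a constant $K$. We define the truncation $\bar a_s=a_s\mathbf 1_{s|a_s|\le K}$, which equals $a_s$ for $s\le\lambda$. For $s\ge\lambda$, we use \eqref{ba} and the inequality $(a_s-\bar a_s)^2\le Cs^{-2}(s|a_s|)^{n+1}$. Since $(n+1)\alpha-2\ge1$, we obtain, for all $s\le1$ and real $\psi$,
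\begin{equation}\label{bH}
|H_s(y,\psi)|+(a_s-\bar a_s)^2(y,\psi)\le Cs\,e^{C[\psi]_{y,s}} .
\end{equation}

\smallskip\noindent
\textbf{Step 2: It\^o's formula.} Let $\psi_s=\psi+\varphi_{s,r}$, which is a martingale as $s$ decreases from $r$ to $0$. We evaluate $a_s,\bar a_s,H_s$ at $(y,\psi_s)$. We write $\iint$ for $\int_0^r\frac{\dd s}s\int\dd y$, and we set
\[
\mathcal M(a)=\int_0^r\!\!\int a_s\,\mathcal W(\dd s,\dd y)-\frac12\iint a_s^2 ,
\]
where the stochastic integral is taken in the direction of decreasing $s$. For fixed $\lambda$ and $\Lambda$, the quantity $\iint a_s^2$ has a deterministic bound, by Step 1 and \eqref{ursell}. Hence $e^{\mathcal M(a)}$ and $e^{\mathcal M(\bar a)}$ have mean one.

We apply It\^o's formula to each exponential in \eqref{defVk} and use \eqref{flow}. Note that $\sum_{k\le n}\zeta^kh_s^k=\frac12a_s^2-H_s$. Also $U_s\to\zeta\mathcal V$ uniformly on real fields as $s\to0$, since $\Cov_s^\lambda\to0$. We get
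\begin{equation}\label{ito}
\zeta\mathcal V(\psi+\varphi_{0,r})=U_r(\psi)+\mathcal M(a)+\iint H_s .
\end{equation}

\smallskip\noindent
\textbf{Step 3: lower bound.} Let $\bar\Q$ have density $e^{\mathcal M(\bar a)}$. By Girsanov's theorem, under $\bar\Q$ the noise $\mathcal W$ is a white noise plus the drift $\bar a_s\,\dd s\,\dd y/s$. Jensen's inequality and \eqref{ito} give
\[
V_r(\psi)\ge\E_{\bar\Q}\big[\zeta\mathcal V(\psi+\varphi_{0,r})-\mathcal M(\bar a)\big]=U_r(\psi)+\E_{\bar\Q}\iint\Big(H_s-\frac12(a_s-\bar a_s)^2\Big).
\]
Since $|\bar a_t|\le K/t$ and $\int|\nabla w_{t,y}(x)|\dd y\le C$, the drift part of $\varphi_{s,r}$ has gradient at most $C/s$. Hence $\E_{\bar\Q}e^{C[\psi_s]_{y,s}}\le Ce^{C[\psi]_{y,r}}$, and \eqref{bH} gives \eqref{lower}.

\smallskip\noindent
\textbf{Step 4: upper bound.} Let $\mathcal F$ be generated by the noise at the scales in $(r,R)$. We apply \eqref{ito} conditionally on $\mathcal F$, with $\psi=\varphi_{r,R}$. Since $e^{\mathcal M(a)}$ has conditional mean one,
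\[
e^{U_r(\psi)-V_r(\psi)}=\E_\Q\Big[\exp\Big(-\iint H_s\Big)\,\Big|\,\mathcal F\Big].
\]
By Jensen's inequality, the left side of \eqref{upper} is at most $\E_\Q\iint H_s$. Here $\psi_s=\varphi_{s,R}$, so \eqref{bH} and Lemma \ref{domination} conclude the proof.
\end{proof}

\subsection{Comparison of two cutoffs}

\begin{prop}\label{cauchy}
Let
\[
\mathcal G^\lambda(\Lambda,\zeta):=\log\Xi^\lambda(\Lambda,\zeta)-\sum_{2p\le n}\zeta^{2p}V_1^{2p}(0),\qquad \delta_1:=\frac{\delta_0}{3+\delta_0}.
\]
For $0<\lambda'\le\lambda\le1$ and any two profiles, we have $|\mathcal G^\lambda(\Lambda,\zeta)-\mathcal G^{\lambda'}(\Lambda,\zeta)|\le C|\Lambda|\lambda^{\delta_1}$.
\end{prop}

\begin{proof}
Let $\lambda\le r\le1\le R$ and $\psi=\varphi_{r,R}$. Under $\Q$, the law of $\psi$ has density $e^{V_r(\psi)-V_R(0)}$ with respect to its Gaussian law. Hence
\[
V_R'(0)-V_R(0)=\log\E_\Q e^{(V_r'-V_r)(\psi)}\ge\E_\Q(V_r'-V_r)(\psi).
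\]
We use \eqref{lower} for $V_r'$, \eqref{upper} for $V_r$, and \eqref{bv} for $U_r'-U_r$. All the resulting expectations are bounded by Lemma \ref{domination}. We find
\[
V_R'(0)-V_R(0)\ge\sum_{2p\le n}\zeta^{2p}\big(V_r'^{2p}(0)-V_r^{2p}(0)\big)-C|\Lambda|\big(r+r^{-2}(\lambda/r)^{\delta_0}\big).
\]
By \eqref{be}, replacing $r$ by $1$ in the sum costs at most $C|\Lambda|r^{-2}(\lambda/r)^{\delta_0}$. The same argument applies with the two models exchanged. We take $r=\lambda^{\delta_1}$ and let $R\to\infty$, using \eqref{IR}.
\end{proof}

\begin{coro}\label{pressure}
Let $2<\beta<4$. If $\nu$ is not an integer, then as $\tau\to0$,
\[
\Pi(\tau)=\sum_{1\le j<\nu}b_j\tau^j+c(\beta)\tau^\nu+O(\tau^{\nu+\delta}).
\]
The function $c$ is independent of $\chi$ and continuous between thresholds, and $c(\beta)=A_p(\beta_p)/\eta_p+O(1)$ near $\beta_p$. If $\nu=p$, then for some constant $b_p'$,
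\[
\Pi(\tau)=\sum_{1\le j<p}b_j\tau^j+b_p'\tau^p+\frac p2A_p(\beta_p)\,\tau^p\log\frac1\tau+O(\tau^{p+\delta}).
\]
\end{coro}

\begin{proof}
Fix a compact interval of values of $\beta$ in $[2,4)$, and a common $n$. We have $n\ge3\nu-1\ge2\nu$. Letting $|\Lambda|\to\infty$ in Proposition \ref{cauchy} gives
\[
P(\lambda,1)-\sum_{2j\le n}B_j(\lambda)=\tilde c(\beta)+O(\lambda^{\delta_1})
\]
uniformly on this interval, with $\tilde c$ independent of $\chi$. The left side is continuous in $\beta$ by Lemma \ref{thermo}, hence so is $\tilde c$. We insert Corollary \ref{vacuum}, and use $\Pi(\lambda^{2\alpha})=\lambda^2P(\lambda,1)$. This gives both expansions, with
\[
c(\beta)=\tilde c(\beta)+\sum_{2j\le n}\frac{A_j(\beta)}{j(\beta_j-\beta)} .\qedhere
\]
\end{proof}

\section{The coefficient at the multipole thresholds}\label{sec5}
This section is devoted to the following computation. The case $p=1$ is part of Proposition \ref{critical}.

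\begin{prop}\label{residue}
For every $p\ge2$, we have $A_p(\beta_p)=\LL_p/p$.
\end{prop}

For a set $S$ of charges, we write
\[
\DD(S)=\prod_{i<j\in S}(z_i-z_j)^{d_id_j},\qquad E_S(t)=\sum_{j\in S}\frac{d_j}{t-z_j}.
\]
Thus $|\DD(S)|^\beta$ is the Boltzmann weight of point charges, and $\DD(\varnothing)=1$.

\subsection{Preliminaries: analytic continuation and sums over cycles}
\subsubsection*{Analytic continuation}
Call a function on $\CC^m$ \emph{admissible} if it is a polynomial in the $(z_i-z_j)^{\pm1}$. For $|S|\ge2$, let $\ord_SG$ be the order in $t$ of $G$ when the points of $S$, in generic position, are contracted by a factor $t\to0$. Given exponents $s=(s_{ij})_{i<j}$, let $s_S=\sum_{i<j\in S}s_{ij}$. The next lemma is a standard consequence of the resolution of the diagonals.

\begin{lem}\label{continuation}
Let $F,G$ be admissible. The function $F\overline G\prod_{i<j}|z_i-z_j|^{2s_{ij}}$, defined for large $\Re s_{ij}$, extends to a meromorphic family of distributions. On an open set $\Omega$, the family is holomorphic near a real point $s$ provided that
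\begin{equation}\label{cond}
s_S\notin\mathbb Z\qquad\text{or}\qquad s_S+|S|-1+\ord_SG>0
\end{equation}
for each $S$ whose points can all coincide in $\Omega$. If $F=G$ and the second condition always holds, then the distribution is given on $\Omega$ by the locally integrable function.
\end{lem}

\begin{proof}
The space of Fulton and MacPherson \cite{FM} is smooth, maps properly onto $\CC^m$, and is isomorphic to it away from the diagonals. The preimage of the diagonals is a divisor with normal crossings, with one component $\{t_S=0\}$ for each $S$. Locally, $z_i-z_j$ is a unit times $\prod_{S\ni i,j}t_S$, and the Jacobian is a unit times $\prod_St_S^{|S|-2}$.

After a partition of unity, the pairing with a test function is thus a finite sum of pairings of $\prod_S|t_S|^{2s_S}t_S^{m_S}\bar t_S^{\,n_S}$ with test functions that are entire in $s$. Here $m_S=|S|-2+\ord_SF$ and $n_S=|S|-2+\ord_SG$. The distribution $|t|^{2s}t^m\bar t^n$ on $\CC$ is meromorphic in $s$, and has poles only where $s+m$ and $s+n$ are both negative integers \cite[Appendix B]{GS}. All the assertions follow.
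\end{proof}

\subsubsection*{Sums over cycles}
Let $S$ be neutral and nonempty. An alternating cycle is an oriented cycle through all the points of $S$ along which the signs alternate. We give an edge between a positive point $x$ and a negative point $y$ the weight $1/(x-y)$. Let $\UU(S)$ be the sum, over alternating cycles, of the product of the edge weights. For a pair, $\UU=(x-y)^{-2}$. The function $\UU(S)$ is homogeneous of degree $-|S|$, and it is unchanged when all signs are reversed.

By Cauchy's identity, $\DD(S)=\pm\det\big(\frac1{x_i-y_j}\big)$, where $x_i$ and $y_j$ are the positive and negative points. Two matchings of the $x_i$ with the $y_j$ form a union of alternating cycles. Hence
\begin{equation}\label{cycles}
\DD(S)^2=\sum_\pi\prod_{J\in\pi}(-1)^{|J|/2-1}\UU(J),
\end{equation}
where $\pi$ runs over the partitions of $S$ into neutral blocks.

\begin{lem}[Merging two cycles]\label{merge}
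Let $S$ be neutral, $a\in S$ and $1\le k<|S|/2$. Summing over the neutral sets $J\subset S$ with $a\in J$ and $|J|=2k$, we have
\[
T_k(S,a):=\sum_J\UU(J)\UU(S\setminus J)\sum_{i\in J}d_i(z_i-z_a)E_{S\setminus J}(z_i)=-\frac12\UU(S).
\]
\end{lem}

\begin{proof}
By symmetry we may assume $d_a=-1$. For a positive $b\in S$, let $S_b=S\setminus\{a,b\}$. As a function of $z_a$, $\UU(S)$ is $O(z_a^{-2})$ at infinity and has simple poles at the positive points. A cycle containing the edge $\{a,b\}$ is obtained by inserting $a$ and $b$ in an edge $\{x,y\}$ of a cycle on $S_b$. Apart from the factor $1/(z_b-z_a)$, at $z_a=z_b=t$ this multiplies the weight by
\[
\frac{x-y}{(x-t)(t-y)}=-\Big(\frac1{t-x}-\frac1{t-y}\Big).
\]
The sum of these factors over all edges is $-2E_{S_b}(t)$. Therefore
\begin{equation}\label{rec}
\UU(S)=-2\sum_{b:\,d_b=1}\frac{E_{S_b}(z_b)\,\UU(S_b)}{z_b-z_a}.
\end{equation}
This is the case $k=1$.

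We proceed by induction on $k$. For $k\ge2$, the function $z_a\mapsto T_k(S,a)$ vanishes at infinity and has only simple poles, at the positive points. By \eqref{rec} applied to $J$, the coefficient of $1/(z_b-z_a)$ is the value at $t=z_b$ of
\[
-2\sum_{J'}E_{J'}(t)\,\UU(J')\UU(S_b\setminus J')\sum_{i\in J'}d_i(z_i-t)E_{S_b\setminus J'}(z_i),
\]
where $J'\subset S_b$ is neutral and $|J'|=2k-2$. This function of $t$ vanishes at infinity, since $E_{J'}(t)=O(t^{-2})$. Its poles are simple, and its residue at $z_j$ is $-2d_jT_{k-1}(S_b,j)=d_j\UU(S_b)$. It is therefore equal to $E_{S_b}(t)\UU(S_b)$, and \eqref{rec} concludes the proof.
\end{proof}

\subsection{A change of variables}
From now on we consider $2p$ charges, $p$ of each sign, with $d_1=1$. We write $\DD$ and $\UU$ for the functions of the full set, and $\mathcal X=\{Z\in\CC^{2p}:z_1=0\}$. For distinct points, let
\[
\varrho_a=\prod_{j\ne a}(z_a-z_j)^{-d_ad_j},\qquad \mathcal R(t)=\prod_j(t-z_j)^{-d_j}.
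\]
Each $\varrho_a$ is homogeneous of degree one, and $\prod_a\varrho_a=\pm\DD^{-2}$. By partial fractions,
\begin{equation}\label{partial}
\mathcal R(t)^{\pm1}=1+\sum_{a:\,d_a=\pm1}\frac{\varrho_a}{t-z_a}.
\end{equation}
Comparing the two expansions at infinity gives $\sum_a\varrho_a=0$.

\begin{lem}\label{map}
The map $(z_2,\dots,z_{2p})\mapsto(\varrho_2,\dots,\varrho_{2p})$ on $\mathcal X$ has complex Jacobian $\pm\UU\prod_{a=1}^{2p}\varrho_a$. Almost every point of $\CC^{2p-1}$ has exactly $p!(p-1)!$ preimages.
\end{lem}

\begin{proof}
\textbf{Step 1: the Jacobian.} The matrix $(\partial\log\varrho_a/\partial z_j)$ has off-diagonal entries $d_ad_j/(z_a-z_j)$, and its rows sum to zero. By the matrix-tree theorem, its minor with $a,j\ge2$ is the sum over the spanning trees directed towards $1$, an edge $a\to j$ having weight $d_ad_j/(z_j-z_a)$. We must show that this sum is $\pm\varrho_1\UU$.

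More generally, let $\mathcal T_q(t,S)$ be the tree sum for a root of charge $q\ge0$ at $t$ and a set $S$ of further points with total charge $-q$. We have $\mathcal T_0(t,S)=\mathbf 1_{S=\varnothing}$. Taking the residue at $t=z_j$ contracts the edge from $j$ to the root. Hence, for $q\ge1$,
\begin{equation}\label{tree}
\mathcal T_q(t,S)=\sum_{j\in S}\frac{qd_j}{t-z_j}\mathcal T_{q+d_j}(z_j,S\setminus j).
\end{equation}
For $q\ge1$, let $F_q(t,S)$ be $\prod_{j\in S}(t-z_j)^{-d_j}$ times the value of $\UU$ on $S$ together with $q$ positive charges at $t$. It is $O(t^{-q})$ at infinity and has only simple poles. At a positive $z_j$, the residue is $F_{q+1}(z_j,S\setminus j)$. At a negative $z_j$, only the cycles in which both neighbors of $j$ lie at $t$ contribute. Merging these three vertices shows that the residue is $q(q-1)F_{q-1}(z_j,S\setminus j)$ if $q\ge2$. It is $\mathbf 1_{S=\{j\}}$ if $q=1$.

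So, if $S$ has $m$ negative points, $(-1)^mF_q/(q-1)!$ also satisfies \eqref{tree}. By induction on $|S|$, it equals $\mathcal T_q$. For $q=1$, this is the desired identity.

\smallskip\noindent
\textbf{Step 2: the degree.} The map is rational with nonzero Jacobian, so the number of preimages is constant outside a proper algebraic subset. It is thus enough to count them when the $\varrho_a$ are real, $d_a\varrho_a>0$, $\sum_a\varrho_a=0$, and no proper nonempty subsum vanishes. By \eqref{partial}, a configuration of distinct points is a preimage if and only if
\begin{equation}\label{crit}
1+\sum_{j:\,d_j=-d_a}\frac{\varrho_j}{z_a-z_j}=0\qquad\text{for all }a .
\end{equation}
We multiply the imaginary part of \eqref{crit} by $\varrho_a\Im z_a$ and sum over $a$. This gives
\[
\sum_{d_a=1,\,d_j=-1}|\varrho_a\varrho_j|\frac{(\Im(z_a-z_j))^2}{|z_a-z_j|^2}=0,
\]
so all the points are real. The residues of $\mathcal R$ are positive, so it has one zero between consecutive poles and one to the left of all of them. Read from the right, the signs are therefore $+,-,\dots,+,-$. There are $(p!)^2$ such orderings.

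Fix one of them. Let $t_m>0$ be the $m$-th gap from the right, and let $\sigma_m$ be the sum of the $\varrho_a$ over the $m$ rightmost points. Then \eqref{crit} says that the gaps form a critical point of the strictly convex function
\[
\sum_{m=1}^{2p-1}\sigma_mt_m-\sum_{d_a=1,\,d_j=-1}|\varrho_a\varrho_j|\log|z_a-z_j| .
\]
If all $\sigma_m>0$, this function is proper and has exactly one critical point. If some $\sigma_m<0$, it is strictly decreasing in $t_m$ and has none. It suffices to impose $\sigma_m>0$ for even $m$. Among the $p$ cyclic shifts of the sequence of pairs $(+,-)$, exactly one has this property, namely the one that starts after the smallest partial sum. The number of preimages is thus $(p!)^2/p$.
\end{proof}

\subsection{Evaluation of the coefficient}

\begin{proof}[Proof of Proposition \ref{residue}]
Fix a real radial function $\theta\in C_c^\infty(\mathcal X\setminus\{0\})$ with $\theta\ge0$ and $\int_0^\infty\theta(tZ)\frac{\dd t}t=1$.

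\smallskip\noindent
\textbf{Step 1: reduction to a regularized integral.} Let $\beta>0$ be small. Since $e^{\pm\beta\g_\lambda(x)}\le C|x|^{-\beta}$ on bounded sets, we may let $\lambda\to0$ in \eqref{defB} by dominated convergence. By Corollary \ref{vacuum}, $A_p(\beta)/\eta_p$ is then given by the integral in \eqref{defB} for the weights
\[
M_1(J)=|\DD(J)|^\beta\exp\Big(-\frac\beta2\sum_{i,j\in J}d_id_j\vartheta(z_i-z_j)\Big).
\]
We insert a smooth cutoff in the differences $z_j-z_1$, equal to $1$ on a ball containing the support of $M_1^T$. We also integrate $z_1$ against a test function of integral one. We then expand $M_1^T$ as a sum over partitions. Each term pairs a tensor product of distributions $|\DD(J)|^\beta$ with a test function that is entire in $\beta$.

We apply Lemma \ref{continuation} to each factor, with $F=G=1$ and $s_{ij}=\beta d_id_j/2$. A set $S$ of total charge $q$ satisfies
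\begin{equation}\label{count}
s_S+|S|-1=\frac\alpha2|S|+\frac\beta4q^2-1 .
\end{equation}
At $\beta=\beta_p$ we have $\alpha=1/p$. If $q\ne0$, then \eqref{count} is at least $\frac\alpha2(|S|-1)>0$. If $q=0$ and $|S|<2p$, it lies in $(-1,0)$. So all terms are regular at $\beta_p$, except the $\binom{2p}p$ terms with a single neutral block. The distribution $|\DD|^\beta$ itself is regular at $\beta_p$ on $\mathcal X\setminus\{0\}$. By analytic continuation,
\[
\frac{A_p(\beta)}{\eta_p}=\frac1{(p!)^2}\big\langle|\DD|^\beta,\phi_\beta\big\rangle+(\text{a function regular at }\beta_p),
\]
where $\phi_\beta\in C_c^\infty(\mathcal X)$, and $\phi_\beta(0)=1$ by neutrality. By homogeneity,
\[
\big\langle|\DD|^\beta,\phi_\beta\big\rangle=\frac{\langle|\DD|^\beta,\theta\rangle}{\eta_p}+\int_0^\infty t^{\eta_p}\big\langle|\DD|^\beta,\theta\,(\phi_\beta(t\,\cdot)-\mathbf 1_{t<1})\big\rangle\frac{\dd t}t .
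\]
This holds for small $\beta$ and extends meromorphically to $\Re\eta_p>-1$. The last integral is regular at $\beta_p$. Hence
\begin{equation}\label{Areg}
A_p(\beta_p)=(p!)^{-2}\big\langle|\DD|^{\beta_p},\theta\big\rangle .
\end{equation}

\smallskip\noindent
\textbf{Step 2: integration by parts.} From now on $\alpha=1/p$. For admissible $F$ and for $G\in\{\DD^2,\UU\}$, we define
\[
(F,G):=\big\langle F\overline G\,|\DD|^{-2\alpha},\theta\big\rangle
\]
by Lemma \ref{continuation} at $s_{ij}=-\alpha d_id_j$. Since $\beta_p=4-2\alpha$, the pairing in \eqref{Areg} is $(\DD^2,\DD^2)$. For $G=\DD^2$, condition \eqref{cond} was checked in Step 1. For $G=\UU$, consider a proper subset $S$ of total charge $q$. An alternating cycle has at most $|S|-\max(1,|q|)$ edges inside $S$, and $s_S=\frac\alpha2(|S|-q^2)$. So $s_S+|S|-1+\ord_S\UU$ is at least $\frac\alpha2|S|$ if $q=0$, and at least
\[
(|q|-1)\Big(1-\frac{|q|}{2p}\Big)+\frac\alpha2(|S|-|q|)>0
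\]
otherwise. In particular, $(\UU,\UU)$ is a convergent integral.

Let $X=(X_i)$ have admissible components, homogeneous of degree $1-2p$, with $X_1=0$. Set
\[
\operatorname{div}_\alpha X=\sum_i\partial_{z_i}X_i-\alpha\sum_{i<j}d_id_j\frac{X_i-X_j}{z_i-z_j}.
\]
We claim that $(\operatorname{div}_\alpha X,G)=0$. Indeed, integration by parts is valid for large $\Re s_{ij}$, and the resulting identity continues to our exponents because \eqref{cond} involves only $G$. It gives
\[
(\operatorname{div}_\alpha X,G)=-\sum_{i\ge2}\langle\Theta_i,\partial_{z_i}\theta\rangle,\qquad \Theta_i=X_i\overline G\,|\DD|^{-2\alpha}.
\]
The distribution $\Theta_i$ is homogeneous of degree $3-4p=1-\dim_\R\mathcal X$. Inserting $1=\int\theta(\cdot/t)\frac{\dd t}t$, we get
\[
\langle\Theta_i,\partial_{z_i}\theta\rangle=\Big\langle\Theta_i,\ \theta\int_0^\infty(\partial_{z_i}\theta)(t\,\cdot)\,\dd t\Big\rangle .
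\]
The inner integral vanishes because $\theta$ is radial and compactly supported away from $0$. This proves the claim.

\smallskip\noindent
\textbf{Step 3: reduction to single cycles.} We write $\equiv$ for equality modulo functions $\operatorname{div}_\alpha X$ as above. Summing over neutral sets $J$, let
\[
Y_k=(-1)^{k-1}\sum_{J\ni1,\ |J|=2k}\UU(J)\,\DD(J^c)^2 .
\]
By \eqref{cycles}, $\DD^2=\sum_{k=1}^pY_k$, and $Y_p=(-1)^{p-1}\UU$. For $k<p$ and $J$ as above, take $X_i=\mathbf 1_{i\in J}(z_i-z_1)\UU(J)\DD(J^c)^2$. Euler's identity and $\sum_{i<j\in J}d_id_j=-k$ give
\[
\operatorname{div}_\alpha X=\Big(k\alpha-1-\alpha\sum_{i\in J}d_i(z_i-z_1)E_{J^c}(z_i)\Big)\UU(J)\,\DD(J^c)^2 .
\]
By \eqref{cycles} and the additivity of $E_S$ in $S$,
\[
E_{J^c}\,\DD(J^c)^2=\sum_{J'}(-1)^{|J'|/2-1}E_{J'}\,\UU(J')\,\DD(J^c\setminus J')^2,
\]
where $J'\subset J^c$ is neutral and nonempty. We sum over $J$ and apply Lemma \ref{merge} to each set $S=J\cup J'$. This yields
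\[
(k\alpha-1)Y_k-\frac\alpha2\sum_{l>k}Y_l\equiv0,\qquad\text{that is,}\qquad \sum_{l\ge k}Y_l\equiv\Big(1-\frac1{2(p-k)}\Big)\sum_{l>k}Y_l .
\]
Therefore $\DD^2\equiv(-1)^{p-1}c_p\UU$, with
\[
c_p=\prod_{j=1}^{p-1}\Big(1-\frac1{2j}\Big)=4^{1-p}\binom{2p-2}{p-1}.
\]
We use Step 2 twice, together with $(\UU,\DD^2)=\overline{(\DD^2,\UU)}$, and obtain
\begin{equation}\label{square}
(\DD^2,\DD^2)=c_p^2\,(\UU,\UU).
\end{equation}

\smallskip\noindent
\textbf{Step 4: conclusion.} We have $|\DD|^{-2\alpha}=\prod_a|\varrho_a|^\alpha$. By Lemma \ref{map},
\[
(\UU,\UU)=\int_{\CC^{2p-1}}\tilde\theta\,\prod_{a=1}^{2p}|\varrho_a|^{\alpha-2}\,\dd\varrho_2\cdots\dd\varrho_{2p},
\]
where $\tilde\theta$ is the sum of $\theta$ over the preimages. It satisfies $\int_0^\infty\tilde\theta(t\varrho)\frac{\dd t}t=p!(p-1)!$ almost everywhere. The measure in this integral is invariant under complex dilations, since $2p\alpha=2$. Integrating over the dilations fixes $\varrho_{2p}=-1$ and produces the factor $2\pi\,p!(p-1)!$. What remains is the $(2p-1)$-fold convolution of $|x|^{\alpha-2}$, evaluated at $1$. The Riesz composition formula states that
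\[
|x|^{2a-2}*|x|^{2b-2}=\pi\frac{\gamma(a)\gamma(b)}{\gamma(a+b)}|x|^{2a+2b-2}\qquad(a,b>0,\ a+b<1).
\]
Since $\gamma(1-x)=1/\gamma(x)$, the convolution equals $\pi^{2p-2}\gamma(\frac1{2p})^{2p}$. With \eqref{Areg} and \eqref{square}, we conclude that
\[
A_p(\beta_p)=\frac{2}{\pi p}\,c_p^2\Big(\pi\gamma\Big(\frac1{2p}\Big)\Big)^{2p}=\frac{\LL_p}p .\qedhere
\]
\end{proof}

\section{The pressure at the critical temperature}\label{sec6}
In this section $\beta=2$. We have $\alpha=1$, and Proposition \ref{cauchy} holds with $n=2$ and $\delta_1=1/7$.

\begin{prop}\label{critical}
We have $A_1(2)=2\pi=\LL_1$, and for $\lambda\le1$,
\[
P(\lambda,1)=2\pi\Big(\log\frac1{\pi\lambda}+\kappa_\chi+\frac12-\gamma_E\Big)+O(\lambda^{1/7}).
\]
\end{prop}

We first take the continuum limit in a fixed disc $\Lambda$. Let $K$ be the operator on $L^2(\Lambda)$ with kernel $1/(x-y)$, and let $\sigma_m$ be its singular values. The first step below follows the treatment of neutral pairs in \cite{BK,BW}.

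\begin{lem}\label{det}
As $\lambda\to0$ along the powers of $1/2$,
\[
\log\Xi^\lambda(\Lambda,1)-Q_1(\Lambda)\longrightarrow\sum_m\big(\log(1+\sigma_m^2)-\sigma_m^2\big).
\]
\end{lem}

\begin{proof}
In this proof, constants may depend on $\Lambda$.

\smallskip\noindent
\textbf{Step 1: uniform integrability.} Let $\widetilde M_s(I)=|M_s^T(I)|$, multiplied by $|z_i-z_j|/s$ when $I=\{i,j\}$ is a neutral pair. Let $\|\cdot\|$ be the $L^{5/4}$ norm with one point fixed. We claim that, for $|I|=k$ and $\lambda\le s\le1$,
\begin{equation}\label{Lq}
\|\widetilde M_s(I)\|\le Cs^{(3k-8)/5}.
\end{equation}
For $k=1$, we have $M_s\le C/s$. For a pair at distance $|x|\le3s$, \eqref{defM} gives $|M_s^T|\le Cs^{-2}$ if the signs agree and $|M_s^T|\le C|x|^{-2}$ otherwise. This proves \eqref{Lq} for $k\le2$.

Let $\mathsf G_s(J,J')=\sum_{i\in J,j\in J'}d_id_j\,s\partial_s\Cov_s^\lambda(z_i-z_j)$. The flow equation for the Ursell functions is
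\[
s\partial_sM_s^T(I)=-\mathsf G_s(I,I)M_s^T(I)-\sum_{\varnothing\ne J\subsetneq I}\mathsf G_s(J,I\setminus J)M_s^T(J)M_s^T(I\setminus J),
\]
and $\mathsf G_s(I,I)\ge0$. The derivatives of order $m$ of $s\partial_s\Cov_s^\lambda$ are $O(s^{-m})$. So each term of the last sum is at most $C\widetilde M_s(J)\widetilde M_s(I\setminus J)\mathbf 1_{\operatorname{diam}I\le Cs}$. By induction, its norm is at most $Cs^{8/5}s^{(3k-16)/5}=Cs^{(3k-8)/5}$. By \eqref{ursell}, $\|M_\lambda^T(I)\|\le C\lambda^{(3k-8)/5}$. The exponent is positive for $k\ge3$, so integrating the equation proves \eqref{Lq}.

For $R\ge1$, we condition on $\varphi_{1,R}$. The law of total cumulance \cite{Br} gives
\[
M_R^T(I)=\sum_\pi\kappa(X_J:J\in\pi)\prod_{J\in\pi}M_1^T(J),\qquad X_J=e^{i\sum_{j\in J}d_j\varphi^\lambda_{1,R}(z_j)},
\]
where $\kappa$ is the joint cumulant. If $\pi$ has at least two blocks, we may replace $X_J$ by $X_J-1$. For a neutral pair, this variable is $O(|z_i-z_j|)$ in every $L^m$, uniformly in $R$ and $\lambda$. Hence $|M_\infty^T(I)|\le C\sum_\pi\prod_{J\in\pi}\widetilde M_1(J)$ for $k\ge3$. By \eqref{Lq}, $M_\infty^T$ is then bounded in $L^{5/4}(\Lambda^k)$, uniformly in $\lambda$.

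\smallskip\noindent
\textbf{Step 2: the Taylor coefficients.} The coefficient of $\zeta^{2p}$ in $\log\Xi^\lambda$ is $(p!)^{-2}\int_{\Lambda^{2p}}M_\infty^T$, with $p$ charges of each sign. For distinct points and small $\lambda$, we have $M_\infty=\mathbf 1_{q=0}\DD\overline\DD$. As in \eqref{cycles}, $M_\infty^T$ is then $(-1)^{p-1}$ times the sum over the $p!(p-1)!$ alternating cycles, with every second edge weight conjugated. For $p\ge2$, each cycle is absolutely integrable, since the operator with kernel $|x-y|^{-1}$ has a Hilbert--Schmidt square. By Step 1, the coefficient converges to $\frac{(-1)^{p-1}}p\operatorname{Tr}(KK^*)^p$. This is the coefficient of $\zeta^{2p}$ in the logarithm of the entire function $\prod_m(1+\zeta^2\sigma_m^2)e^{-\zeta^2\sigma_m^2}$.

\smallskip\noindent
\textbf{Step 3: continuation to $\zeta=1$.} The function $G_\lambda(\zeta)=\Xi^\lambda(\Lambda,\zeta)e^{-\zeta^2V_1^2(0)}$ is entire and even. By Proposition \ref{cauchy}, on $[-2,2]$ it is uniformly bounded and $|G_\lambda-G_{\lambda/2}|\le C\lambda^{1/7}$. We also have $|V_1^2(0)|\le C(1+|\log\lambda|)$ and $|\Xi^\lambda(\Lambda,\zeta)|\le\Xi^\lambda(\Lambda,|\zeta|)$. Thus $|G_\lambda|\le C\lambda^{-C}$ on the complex disc $|\zeta|\le2$.

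We apply the two-constants theorem in this disc, slit along $[-1,1]$. It gives $|G_\lambda-G_{\lambda/2}|\le C\lambda^{1/14}$ on a complex neighborhood of $[-1,1]$ that does not depend on $\lambda$. So $G_\lambda$ converges there to a holomorphic function. In particular $Q_1(\Lambda)-V_1^2(0)=\frac12G_\lambda''(0)$ converges, and $\Xi^\lambda e^{-\zeta^2Q_1(\Lambda)}$ has a holomorphic limit. Step 2 identifies this limit near $0$, and hence at $\zeta=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{critical}]
Let $\Lambda=B(0,L)$.

\smallskip\noindent
\textbf{Step 1: the singular values.} Let $j_{l,m}$ be the positive zeros of the Bessel function $J_l$. The singular values of $K$ are the numbers $2\pi L/j_{l,m}$ with $l\ge0$ and $m\ge1$, each taken twice. We recall the argument, compare \cite{AH,JMP}.

The operator $K$ maps the angular mode $l+1$ to the mode $l$, and $\bar\partial K=\pi$, $\partial K^*=-\pi$. If $Kf=\sigma h$ and $K^*h=\sigma f$, then $f$ and $h$ both solve $-\Delta v=(2\pi/\sigma)^2v$. Suppose that $h$ has mode $l\ge0$. Outside $\Lambda$, the function $Kf\in H^1_{\rm loc}(\R^2)$ is holomorphic, decays and has mode $l$, so it vanishes. Thus $h=0$ on $\partial\Lambda$, and $J_l(2\pi L/\sigma)=0$. Conversely, take such a Dirichlet eigenfunction $h$ and let $f=\frac\sigma\pi\bar\partial h$. Then $Kf=\sigma h$, and $K^*h-\sigma f$ is antiholomorphic in $\Lambda$ with mode $l+1\ge1$, hence zero. The modes $l\le-1$ are treated in the same way, with the roles of $f$ and $h$ exchanged. They give the zeros of $J_{|l+1|}$.

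\smallskip\noindent
\textbf{Step 2: the determinant.} Let $x=2\pi L$, and let $\mathcal D(x)$ be the limit in Lemma \ref{det}. We have $\prod_m(1+x^2/j_{l,m}^2)=l!(2/x)^lI_l(x)$ and $\sum_mj_{l,m}^{-2}=\frac1{4(l+1)}$. Therefore
\[
\mathcal D'(x)=2\sum_{l\ge0}\Big(\frac{I_{l+1}(x)}{I_l(x)}-\frac x{2(l+1)}\Big).
\]
Let $\phi(t)=x/(t+\sqrt{t^2+x^2})$. Amos' inequalities \cite{Am} state that $\phi(l+1)\le I_{l+1}(x)/I_l(x)\le\phi(l)$. The function $\phi$ decreases from $1$, and $\int_0^m\phi=\frac x4+\frac x2\log\frac{2m}x+o(1)$ as $m\to\infty$. Hence $\mathcal D'(x)=x(\log\frac2x+\frac12-\gamma_E)+O(1)$ uniformly in $x>0$. Integrating, we get
\begin{equation}\label{Dasymp}
\frac{\mathcal D(2\pi L)}{|\Lambda|}=2\pi\Big(\log\frac1{\pi L}+1-\gamma_E\Big)+O(1/L).
\end{equation}

\smallskip\noindent
\textbf{Step 3: one dipole.} Let $y\in\Lambda$ be at distance at least $2\lambda$ from the boundary. The two parts of any chord through $y$ have lengths with product $L^2-|y|^2$. In polar coordinates around $y$, we thus find
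\[
\int_\Lambda e^{2\g_\lambda(x-y)}\dd x=2\pi(\kappa_\chi+|\log\lambda|)+\pi\log(L^2-|y|^2).
\]
It follows that $Q_1(\Lambda)/|\Lambda|=2\pi(\log\frac L\lambda+\kappa_\chi-\frac12)+o_\lambda(1)$. With Lemma \ref{det} and \eqref{Dasymp}, we obtain, along the powers of $1/2$,
\begin{equation}\label{finite}
\lim_{\lambda\to0}\Big(\frac{\log\Xi^\lambda(\Lambda,1)}{|\Lambda|}-2\pi|\log\lambda|\Big)=2\pi\Big(\kappa_\chi-\log\pi+\frac12-\gamma_E\Big)+O(1/L).
\end{equation}

\smallskip\noindent
\textbf{Step 4: exchanging the limits.} For a pair we have $|M_1^T|\le C|x|^{-2}\mathbf 1_{|x|\le3}$, and $|\Lambda\setminus(\Lambda+x)|\le CL|x|$. Hence $V_1^2(0)/|\Lambda|=B_1(\lambda)+O(1/L)$, uniformly in $\lambda$. By Proposition \ref{cauchy} and Corollary \ref{vacuum}, the values of
\[
|\Lambda|^{-1}\log\Xi^\lambda(\Lambda,1)-A_1(2)|\log\lambda|
\]
at $\lambda$ and at any $\lambda'\le\lambda$ differ by $O(\lambda^{1/7}+1/L)$. Here we used that the error in Corollary \ref{vacuum} is $O(\lambda^{\delta_0})$ at a threshold. Letting $\lambda'\to0$ and comparing with \eqref{finite} gives $A_1(2)=2\pi$. Letting then $L\to\infty$ gives the result, by Lemma \ref{thermo}.
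\end{proof}

\section{Legendre transform and proof of Theorem \ref{th1}}\label{sec7}

\begin{proof}[Proof of Theorem \ref{th1}]
The first assertion is in Lemma \ref{thermo}. By Propositions \ref{residue} and \ref{critical}, $A_p(\beta_p)=\LL_p/p$ for all $p\ge1$. Item (4) then follows from Corollary \ref{pressure}. Indeed, $c$ tends to $-\infty$ at the left end of each interval and to $+\infty$ at the right end. It remains to evaluate \eqref{legendre}.

\smallskip\noindent
\textbf{Step 1: the case $\beta=2$.} By \eqref{scaling}, $P(\lambda,\zeta)=\zeta^2P(\lambda\zeta,1)$. Let $t=1/(2\pi\zeta^2)$, and let $\ell=|\log\lambda|+\kappa_\chi-\gamma_E+\frac12\log\frac2\pi$. For $\zeta\le1$, Proposition \ref{critical} gives
\[
P(\lambda,\zeta)-2\log\zeta=\frac1t\Big(\ell+\frac12+\frac12\log t\Big)+\log(2\pi t)+O(\lambda^{1/7}).
\]
The derivative of the main term is $t^{-2}(t-\frac12\log t-\ell)$. For small $\lambda$, its minimum on $t\ge1/(2\pi)$ is therefore attained at $t_\lambda$, and equals $1+\frac1{2t_\lambda}+\log(2\pi t_\lambda)$. The value at $\zeta=1$ is of order $\ell$, which is larger. By convexity in $\log\zeta$, the range $\zeta>1$ can be discarded. This proves \eqref{main1}.

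\smallskip\noindent
\textbf{Step 2: the case $2<\beta<4$.} Set $\zeta^2\lambda^{2\alpha}=\lambda^2t/\Zb$. By \eqref{legendre} and \eqref{scaling},
\[
f(\beta,\lambda)=(2-\beta)\log\lambda+\log\Zb-2+\min_{t>0}\Psi_\lambda(t),\qquad \Psi_\lambda(t)=\lambda^{-2}\Pi(\lambda^2t/\Zb)-\log t .
\]
Since $b_1=\Zb$, the function $\Psi_\lambda$ tends to $t-\log t$. It is convex in $\log t$, so for small $\lambda$ its minimum is attained in $[\frac12,2]$. On this interval, Corollary \ref{pressure} gives
\[
\Psi_\lambda(t)=\Psi^0(\lambda^2,t)+\Psi^1_\lambda(t)+O(\lambda^{2\nu-2+\delta}).
\]
Here $\Psi^0(x,t)$ is $t-\log t$ plus a polynomial in $(x,t)$ that vanishes at $x=0$, and
\[
\Psi^1_\lambda(t)=\begin{cases}c(\beta)\Zb^{-\nu}\lambda^{2\nu-2}t^\nu&\text{if }\nu\notin\mathbb N,\\[2pt] \frac12\LL_p\Zb^{-p}\lambda^{2p-2}t^p\log\big(\Zb/(\lambda^2t)\big)&\text{if }\nu=p.\end{cases}
\]
For small $x$, the function $\Psi^0(x,\cdot)$ is uniformly convex on $[\frac12,2]$. By the implicit function theorem, its minimizer is $1+O(x)$, and its minimum is analytic in $x$ and equal to $1$ at $x=0$. The $C^1$ norm $\varepsilon$ of $\Psi_\lambda^1$ is $O(\lambda^{2\nu-2}|\log\lambda|)$. Hence
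\[
\min\Psi_\lambda=\min\Psi^0(\lambda^2,\cdot)+\Psi_\lambda^1(1)+O\big(\varepsilon^2+\varepsilon\lambda^2+\lambda^{2\nu-2+\delta}\big).
\]
We expand the first term in powers of $\lambda^2$, and absorb the powers $\lambda^{2j}$ with $j>\nu-1$ in the error. When $\nu=p$, we include the term in $\log\Zb$ in $m_{p-1}$. This proves \eqref{main2} and \eqref{main3}.
\end{proof}

\section{Gaussian control on linear statistics}\label{sec8}
Gaussian bounds on charge fluctuations are classical in the grand-canonical ensemble \cite{FP}. They extend to the neutral canonical ensemble because its partition function is an absolute moment of an imaginary chaos, a representation used in \cite{LSZ}. One further inequality handles the difference between the point charges and the smeared ones.

\begin{proof}[Proof of Theorem \ref{th2}]
Let $A=\|\nabla\xi_0\|_{L^\infty}$. By neutrality, we may assume $\xi(0)=0$. We cut $\xi$ off at distance $\sqrt N$ from $\Lambda_N$ and mollify it at scale $\lambda$. This gives $\psi\in C_c^\infty(\R^2)$ such that $h:=\xi-\psi^\lambda$ satisfies
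\[
\int|\nabla\psi|^2\le CA^2,\qquad \sup_{\Lambda_N}|h|\le\frac{CA\lambda}{\sqrt N}.
\]
Let $\varphi$ be the Gaussian field with covariance $\beta\g$, indexed by neutral densities. Set $\phi(x)=\varphi(\chi_\lambda(\cdot-x)-\chi_\lambda)$ and $X=\varphi(-\Delta\psi/(2\pi\beta))$. Then $\E X^2=\frac1{2\pi\beta}\int|\nabla\psi|^2$, and for a neutral configuration,
\[
e^{-\beta\F_\lambda+\sum_jd_j\psi^\lambda(z_j)}=e^{\beta N\g_\lambda(0)+\frac12\E X^2}\,\E\,e^{i\sum_jd_j\phi(z_j)-iX}.
\]
Let $S_1=\int_{\Lambda_N}e^{i\phi}\cosh h$ and $S_2=\int_{\Lambda_N}e^{i\phi}\sinh h$. Integrating over the positions, we get
\[
\ZN\,\E_{\PN}e^{\Fluct_N(\xi)}=e^{\beta N\g_\lambda(0)+\frac12\E X^2}\,\E\Big[e^{-iX}(S_1+S_2)^N\,\overline{(S_1-S_2)}^{\,N}\Big].
\]
Now
\[
|S_1+S_2||S_1-S_2|\le|S_1|^2+|S_2|^2=\iint_{\Lambda_N^2}\cosh\big(h(x)+h(y)\big)e^{i\phi(x)-i\phi(y)}\dd x\,\dd y .
\]
We insert this bound and compute the Gaussian expectation again. With $x_i$ and $y_i$ the positive and negative points, we find
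\[
\E_{\PN}e^{\Fluct_N(\xi)}\le e^{\frac12\E X^2}\,\E_{\PN}\prod_{i=1}^N\cosh\big(h(x_i)+h(y_i)\big)\le\exp\Big(\frac12\E X^2+2N\sup_{\Lambda_N}h^2\Big).
\]
This proves the theorem.
\end{proof}

\end{document}
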